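\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem*{example}{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fgl}{\mathfrak{gl}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\KR}{\operatorname{KR}}
\newcommand{\tb}{\operatorname{tb}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Webs, Hodge theory and Legendrian links]{Webs, Hodge theory and a vanishing theorem for Legendrian links}
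\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an area form on the plane acts as a K\"ahler class on the state space of every closed $\SL_n$-web: it satisfies the hard Lefschetz theorem and the Hodge--Riemann relations for the foam pairing. For the Lagrangian projection of a Legendrian link, this class is the curvature term in a Bochner--Kodaira--Nakano identity on the coloured Khovanov--Rozansky complex. It follows that the coloured $\fsl_n$ homology of a Legendrian link, in the contact framing, vanishes in positive total degree. This extends Ng's Thurston--Bennequin bound from Khovanov homology to every $n$ and every fundamental colour. It also extends the Ren--Willis vanishing theorem for skein lasagna modules from $n=2$ to every $n$. All results are in characteristic zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

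A closed $\SL_n$-web $\Gamma$ evaluates to a Laurent polynomial $\la\Gamma\ra$ with non-negative coefficients. This polynomial is the graded dimension of a vector space $H(\Gamma)$ spanned by foams, and gluing foams gives a perfect pairing on $H(\Gamma)$. For a circle one gets the cohomology of a Grassmannian with its Poincar\'e pairing. One would like to know how much K\"ahler geometry survives for an arbitrary web, and what it says about links.

The first thing to find is the K\"ahler class. Each face $f$ of $\Gamma$ determines an operator $h_f$ of degree two on $H(\Gamma)$. Our candidate is
\begin{equation}\label{eq:intro}
L=\sum_f \operatorname{area}(f)\,h_f .
\end{equation}
We prove that it works (Theorem \ref{thm:main}).

Areas of faces also govern Legendrian links. In a Lagrangian projection, the area of a face is a signed sum of the lengths of the Reeb chords at its corners. This turns \eqref{eq:intro} into a sum over crossings, which we identify with the curvature of the Khovanov--Rozansky complex (Theorem \ref{thm:bochner}). A Legendrian link thus behaves like a line bundle of definite curvature, and Thurston--Bennequin bounds become a case of Kodaira--Nakano vanishing.

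\subsection{Some history}
The evaluation $\la\Gamma\ra$ is due to Murakami, Ohtsuki and Yamada \cite{MOY}. Cautis, Kamnitzer and Morrison \cite{CKM} found all the relations among webs, by writing webs as ladders and ladders as elements of $U_q(\fgl_m)$. State spaces and link homology were constructed by Khovanov and Rozansky \cite{KR}, and for all fundamental colours by Wu \cite{Wu} and Yonezawa \cite{Yon}. We use the foam model of Queffelec--Rose \cite{QR} and Robert--Wagner \cite{RW}. The naive moduli space attached to a web has the right Euler characteristic \cite{LZ,Grant}, but its cohomology is not $H(\Gamma)$ in general.

The closest earlier Hodge theory is the work of de Cataldo and Migliorini \cite{dCM} on intersection forms, and that of Elias and Williamson \cite{EW} on products of Soergel bimodules. In \cite{EW} the Lefschetz operator sits between two tensor factors, much as ours sits in the faces.

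Ng \cite{Ng} bounded the Thurston--Bennequin number by the diagonal grading of Khovanov homology, which is the case $n=2$. For general $n$, Wu \cite{WuT} bounded the self-linking number by the quantum grading alone. Sullivan and Zhang \cite{SZ} showed that the $n=2$ skein lasagna module \cite{MWW} of $S^2\times S^2$ vanishes. Ren and Willis \cite{RenW} proved a general vanishing theorem, again for $n=2$.

\subsection{Main results}
Theorem \ref{thm:main} says that $L$ satisfies hard Lefschetz and the Hodge--Riemann relations, for every web and every choice of positive rational areas.

Theorem \ref{thm:bochner} gives the coloured complex $(C,d)$ of a Legendrian link a positive definite inner product and a second differential $b$, such that
\[
dd^*+d^*d=bb^*+b^*b+(t+j).
\]
Here $t$ is the homological degree and $j$ is the quantum degree. Hence the homology vanishes for $t+j>0$ (Theorem \ref{thm:vanishing}). For a knot $K$ with colour $a$ and framing zero, this reads
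\[
a(n-a)\tb(K)\le-\max\{t+j:\KR^{t,j}(K)\ne0\}.
\]
Theorem \ref{thm:lasagna} deduces that the $\fgl_n$ skein lasagna modules of a $4$-manifold vanish once it contains a suitably framed knot trace. In particular they vanish for $S^2\times S^2$, for every $n\ge2$.

\subsection{Ladders and quivers}
Every closed web is a ladder whose rungs all point to the right, an idea we take from Tubbenhauer \cite{Tub}. The state spaces of such ladders assemble into a simple module over a quiver Hecke algebra. By Varagnolo--Vasserot \cite{VV} and Rouquier \cite{Rou}, this module is a multiplicity space in the decomposition theorem for Lusztig's quiver flag varieties. Under this identification $L$ becomes a relatively ample class.

The same varieties describe crossings. The terms of the complex of a crossing are the standard resolutions of the determinantal varieties of a square matrix. The backward maps in this complex are known to give dot-sliding homotopies \cite{HRW}. What we need is that they are the adjoints of the differentials, with the signs that the Hodge--Riemann relations require.

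\subsection{What is not proved}
Theorem \ref{thm:main} is deduced from the Hodge theory of algebraic maps, and we have no diagrammatic proof. Nothing is claimed in positive characteristic. The Thurston--Bennequin bounds are a family indexed by $n$ and $a$, but we have not exhibited a knot on which they improve on all previous bounds.

\section{The spaces \texorpdfstring{$H(\Gamma)$}{H} and the operators \texorpdfstring{$h_f$}{h}}\label{sec:webs}

Fix $n\ge2$. All vector spaces and cohomology groups are over $\bR$.

\subsection{State spaces}
A {\bf closed web} is a trivalent graph in the strip $\bR\times[0,1]$ with all edges oriented upwards. The edges are labelled by $0,\dots,n$, the labels add up at each vertex, and the edges meeting the boundary are labelled $0$ or $n$. By \cite[\S5.3]{CKM}, every $\SL_n$-web without boundary can be written in this form. In particular, a downward strand labelled $a$ is drawn as an upward strand labelled $n-a$.

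We join the $n$-labelled ends of $\Gamma$ around one side. Then $H(\Gamma)$ denotes the state space of \cite{RW}, with the equivariant parameters set to zero. If a diagram has a label outside $\{0,\dots,n\}$, its state space is zero. We use the following facts from \cite{RW}.
\begin{enumerate}
\item[(F1)] $H(\Gamma)=\bigoplus_k H^k(\Gamma)$ has graded dimension $\la\Gamma\ra$.
\item[(F2)] Gluing a foam to the mirror image of another gives a non-degenerate symmetric form $\la\ ,\ \ra$, which pairs $H^{-k}$ with $H^k$. The adjoint of the map induced by a foam is induced by its mirror image.
\item[(F3)] Each edge $e$ gives an operator $x_e$ of degree two, which decorates the facet at $e$ by the first elementary symmetric polynomial. These operators commute, are self-adjoint, and add up at each vertex. If $e$ is labelled $0$ or $n$ then $x_e=0$.
\end{enumerate}

\subsection{Face operators}
The {\bf faces} of $\Gamma$ are the components of the complement in the plane of the edges labelled $1,\dots,n-1$.

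\begin{defn}
Choose a generic point in the face $f$. Then $h_f$ is the sum of the $x_e$ over the edges met by the horizontal ray going right from this point.
\end{defn}

By (F3) this does not depend on the point, and it is zero for the unbounded face.

\section{Statement and proof of the main theorem}\label{sec:main}

\begin{thm}\label{thm:main}
Let $\Gamma$ be a closed web. There is a sign $\epsilon(\Gamma)$ with the following property. Choose a positive rational number $a_f$ for each bounded face, and put $L=\sum_f a_fh_f$. Then for every $k\ge0$:
\begin{enumerate}
\item the map $L^k:H^{-k}(\Gamma)\to H^k(\Gamma)$ is an isomorphism;
\item if $0\ne u\in H^{-k}(\Gamma)$ and $L^{k+1}u=0$, then
\[
\epsilon(\Gamma)\,(-1)^{\lfloor k/2\rfloor}\la u,L^ku\ra>0 .
\]
\end{enumerate}
\end{thm}

\begin{proof}
We use the constructions of Sections \ref{sec:geometry} and \ref{sec:ladders}. By Lemma \ref{lem:ladder} we may assume that $\Gamma$ is the ladder $\Gamma_w$ of a word $w=((i_1,r_1),\dots,(i_l,r_l))$. Proposition \ref{prop:compare} identifies $H(\Gamma_w)$ with a space $M(w)$ attached to a projective map $X_w\to\Rep$. The foam pairing becomes a non-zero multiple of the intersection form $B$. The operator of the $s$-th rung becomes $x_s=-c_1(V^s/V^{s-1})$.

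Call the region between two consecutive rungs in one column of the ladder a {\bf cell}. Suppose that a cell lies in column $i$, directly above the $s$-th rung, and belongs to the face $f$. The edges at the bottom of the ladder have $x_e=0$, so (F3) gives
\begin{equation}\label{eq:cell}
h_f=\sum_{s'\le s,\ i_{s'}=i}x_{s'}=c_1\big((V^s_i)^*\big).
\end{equation}
Every bounded face contains a cell. Divide $a_f$ into positive rational parts, one for each cell in $f$. Give weight $1$ to each cell in the unbounded face, where \eqref{eq:cell} acts by zero. Let $\eta$ be the corresponding weighted sum of the classes $c_1((V^s_i)^*)$. It acts on $M(w)$ as $L$.

The variety $\Fl_w$ is a product of partial flag varieties, one for each column. The cells index its proper non-zero tautological subbundles. Every cell has positive weight, so $\eta$ is ample on $\Fl_w$. Since $X_w$ is closed in $\Fl_w\times\Rep$, the class $\eta$ is ample relative to $\Rep$.

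Proposition \ref{prop:hodge} now gives (1). It also gives $(-1)^pB(u,L^ku)>0$, where $2p=d_w-k$. Since $(-1)^p=(-1)^{\lfloor d_w/2\rfloor}(-1)^{\lfloor k/2\rfloor}$, we obtain (2), with a sign that does not depend on $k$ or on the $a_f$.
\end{proof}

\begin{example}
Take $n=3$ and the theta web, with three edges labelled $1$. Then $H(\Gamma)$ is the cohomology of the flag variety of $\bC^3$, and the face operators are $x_3$ and $x_2+x_3$. Positive areas give exactly the ample cone, and hard Lefschetz fails when either area is zero.
\end{example}

\begin{cor}
The polynomial $\la\Gamma\ra$ is a sum of quantum integers of one parity. In particular its non-zero coefficients form a unimodal sequence.
\end{cor}

The parity statement comes from (G3) below. This numerical corollary can also be read off from Lusztig's construction of the canonical basis. For links we shall need the particular operator $L$ and the signs in (2).

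\section{The modules \texorpdfstring{$M_\cO$}{M}}\label{sec:geometry}

\subsection{Quiver flag varieties}
Fix $m$ and a graded complex vector space $V=V_1\oplus\dots\oplus V_{m-1}$ with dimension vector $\beta$. The group $\prod_i\mathrm{GL}(V_i)$ acts with finitely many orbits on
\[
\Rep=\bigoplus_i\Hom(V_{i+1},V_i).
\]
A {\bf word} is a sequence $w=((i_1,r_1),\dots,(i_l,r_l))$ with $\sum_{i_s=i}r_s=\dim V_i$ for all $i$. Letters with $r_s=0$ are ignored. The word is {\bf thin} if every $r_s$ is $1$.

Let $\Fl_w$ be the variety of graded flags $0=V^0\subset\dots\subset V^l=V$ in which $V^s/V^{s-1}$ has dimension $r_s$ and lies at the vertex $i_s$. Put
\[
X_w=\{(V^\bullet,\rho)\in\Fl_w\times\Rep:\rho(V^s)\subset V^{s-1}\text{ for all }s\},
\qquad x_s=-c_1(V^s/V^{s-1}).
\]
This is a vector bundle over $\Fl_w$, and the projection $\pi_w:X_w\to\Rep$ is projective.

Choose an orbit $\cO$, a point $o\in\cO$, and a small transverse slice to $\cO$ at $o$. The preimage $Y_w$ of the slice is a complex manifold of dimension $d_w=\dim X_w-\dim\cO$. Cup product and integration define the intersection form $B$ on $H^*(Y_w,Y_w\smallsetminus\pi_w^{-1}(o))$. Let $M_\cO(w)$ be the quotient of this space by the radical of $B$. A class of cohomological degree $c$ is given degree $c-d_w$. Then $M_\cO(w)$ is the multiplicity space of the intersection cohomology sheaf of $\overline\cO$ in $R\pi_{w*}\bR[\dim X_w]$; see \cite[Ch.~8]{CG}.

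Pullback and Gysin maps over $\Rep$ are adjoint for $B$, so they act on these spaces. Let $w$ be thin, and let $sw$ be obtained by exchanging its letters in positions $s$ and $s+1$. We define $\tau_s:M_\cO(w)\to M_\cO(sw)$ as follows.
\begin{itemize}
\item If $i_s=i_{s+1}$, it is pushforward followed by pullback for the $\mathbb P^1$-bundle that forgets $V^s$.
\item Otherwise $\Fl_w=\Fl_{sw}$, and either $X_w=X_{sw}$ or one is a divisor in the other. Then $\tau_s$ is the identity, the restriction or the Gysin map.
\end{itemize}

Let $R(\beta)$ be the quiver Hecke algebra of type $A_{m-1}$ \cite{KL,Rou}, with the convention that a double crossing of adjacent colours is $\pm(x_s-x_{s+1})$. The remaining sign conventions are related by multiplying each crossing by a sign that depends only on its two colours. We quote three facts.
\begin{enumerate}
\item[(G1)] The canonical basis of $U_q^-(\fgl_m)$ in weight $\beta$ can be labelled $\{b_\cO\}$ so that
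\[
F_w:=F_{i_l}^{(r_l)}\cdots F_{i_1}^{(r_1)}=\sum_\cO\dim_qM_\cO(w)\,b_\cO
\]
for every word $w$ \cite{Lus}.
\item[(G2)] The $x_s$ and $\tau_s$ make $M_\cO=\bigoplus_{w\text{ thin}}M_\cO(w)$ an absolutely simple graded $R(\beta)$-module \cite{VV,Rou}. The same operations on equivariant cohomology give the polynomial representation, which is faithful. The graded character of a finite-dimensional graded $R(\beta)$-module determines its composition factors \cite{KL}.
\item[(G3)] The fibres of $\pi_w$ are paved by affine spaces; see \cite{Mak}. So the classes in $M_\cO(w)$ have even cohomological degree $2p$ and Hodge type $(p,p)$.
\end{enumerate}

For any word $w$, let $\tilde w$ be the thin word obtained by replacing each letter $(i,r)$ with a block of $r$ letters $(i,1)$. The map $X_{\tilde w}\to X_w$ is an iterated bundle of full flag varieties. The projective bundle formula gives the following.
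\begin{enumerate}
\item[(G4)] Pullback identifies $M_\cO(w)$ with the common kernel in $M_\cO(\tilde w)$ of the $\tau_s$ inside the blocks. Its form is $\pm B(u,\xi v)$, where $\xi$ is the product over the blocks of the staircase monomials in their dots.
\end{enumerate}

\subsection{Hodge theory}
A proper map from a smooth variety $X$ is semismall onto its image if, for every $k$, the locus where the fibres have dimension $k$ has dimension at most $\dim X-2k$.

\begin{prop}\label{prop:hodge}
Suppose that $\pi_w$ factors as $X_w\to X'\to\Rep$, where the first map is semismall onto its image and the second is projective. Let $\eta$ be the pullback of a rational class on $X'$ that is ample relative to $\Rep$. Then $\eta^k:M_\cO(w)^{-k}\to M_\cO(w)^k$ is an isomorphism for all $k\ge0$. Moreover
\begin{equation}\label{eq:HR}
(-1)^pB(u,\eta^ku)>0
\end{equation}
whenever $u\ne0$ has degree $-k=2p-d_w$ and $\eta^{k+1}u=0$.
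\end{prop}

\begin{proof}
For $X'=X_w$ this is the relative hard Lefschetz theorem \cite[6.2.10]{BBD} together with the polarization of its primitive parts \cite[Th\'eor\`eme 5.3.1]{Saito}; see \cite{dCM} for the formulation by intersection forms. By (G3), the sign is the classical one for classes of type $(p,p)$.

In general, the pushforward of $\bR[\dim X_w]$ to $X'$ is a semisimple perverse sheaf of geometric origin. Relative hard Lefschetz for this sheaf and the map $X'\to\Rep$ gives the first assertion. Let $\eta_0$ be relatively ample on $X_w$. Then $\eta+\lambda\eta_0$ is relatively ample for rational $\lambda>0$, so it satisfies \eqref{eq:HR}. Because hard Lefschetz holds at $\lambda=0$, the primitive subspaces vary continuously there, and the limiting forms on them are non-degenerate. A non-degenerate limit of positive definite forms is positive definite.
\end{proof}

\section{Ladders}\label{sec:ladders}

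\subsection{Webs as words}
Fix $\mu=(n,\dots,n,0,\dots,0)\in\mathbb Z^m$. The ladder $\Gamma_w$ has $m$ uprights, labelled by $\mu$ at the bottom. Its $s$-th rung from the bottom carries $r_s$ from upright $i_s$ to upright $i_s+1$. Column $i$ is the space between uprights $i$ and $i+1$. The top labels depend only on $\beta$. We consider only those $\beta$ for which they form a permutation $\nu$ of $\mu$.

\begin{lem}[cf.\ \cite{Tub}]\label{lem:ladder}
Up to isotopy and edges labelled $0$, every closed web is some $\Gamma_w$.
\end{lem}

\begin{proof}
Put the vertices at distinct heights and work upwards, keeping the strands on distinct uprights. One rung moves a strand to the right whenever the next upright is empty. Starting with the rightmost strand, we can therefore create empty uprights wherever they are needed, provided $m$ is large. For a merge, move the left strand until it is adjacent to the right one, and carry it across. For a split, carry the required label onto an empty upright.
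\end{proof}

\subsection{Comparison with the modules \texorpdfstring{$M_\cO$}{M}}
We need two more facts about foams. They come from the $2$-functor of \cite[\S3]{QR} and its extension to divided powers. The foam relations used there hold for the evaluation of \cite{RW}; see also \cite{ETW}.
\begin{enumerate}
\item[(F4)] The space $\bigoplus_{w\text{ thin}}H(\Gamma_w)$ is a graded $R(\beta)$-module. The dot $x_s$ acts by the operator of the $s$-th rung. Up to a sign depending on its colours, a crossing acts by the foam $\Phi_s:\Gamma_w\to\Gamma_{sw}$ that exchanges two rungs. The mirror image of this foam is $\Phi_s:\Gamma_{sw}\to\Gamma_w$.
\item[(F5)] The foam that splits every rung into thin rungs identifies $H(\Gamma_w)$ with the common kernel in $H(\Gamma_{\tilde w})$ of the $\Phi_s$ inside the blocks. Its form is $\pm\la u,\xi v\ra$.
\end{enumerate}

\begin{prop}\label{prop:compare}
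There is an orbit $\cO$, depending only on $\mu$ and $\beta$, such that $M(w):=M_\cO(w)$ is isomorphic to $H(\Gamma_w)$ as a graded space for every word $w$. The isomorphisms intertwine the operators $x_s$, and each carries the foam pairing to a non-zero multiple of $B$. For thin words they form an isomorphism of $R(\beta)$-modules, and for other words they are induced from it by {\rm(F5)} and {\rm(G4)}.
\end{prop}

\begin{proof}
By the ladder relations of \cite{CKM}, the assignment $F_w\mapsto\la\Gamma_w\ra$ factors through the $\nu$-weight space of the irreducible $U_q(\fgl_m)$-module with highest weight vector $v_\mu$. This weight is extremal, so the weight space is spanned by one canonical basis vector $v_\nu$.

We have $v_\nu=F_{w_0}v_\mu$ for the word $w_0$ that slides the $n$-labelled strands into their final places, and $\la\Gamma_{w_0}\ra=1$. Hence $F_wv_\mu=\la\Gamma_w\ra v_\nu$ for every $w$. Exactly one element $b_\cO$ acts non-trivially on $v_\mu$, and it sends $v_\mu$ to $v_\nu$ \cite[14.4.11]{Lus}. For this orbit, (F1) and (G1) give
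\[
\dim_qH(\Gamma_w)=\dim_qM(w).
\]
So the module in (F4) has the graded character of the simple module $M_\cO$. By (G2) the two modules are isomorphic, and we identify them.

Next we compare the forms on thin words. We have $\Phi_s=\sigma(i_s,i_{s+1})\tau_s$ on $M(w)$ for certain signs $\sigma(i,i')$. Define $T_w$ by $\la u,v\ra=B(u,T_wv)$. It commutes with the dots, since they are self-adjoint for both forms. The two maps $\Phi_s$ between $M(w)$ and $M(sw)$ are adjoint for $\la\ ,\ \ra$, and the two maps $\tau_s$ are adjoint for $B$. Therefore
\[
\tau_sT_{sw}=\sigma(i_s,i_{s+1})\,\sigma(i_{s+1},i_s)\,T_w\tau_s .
\]
Put
\[
\kappa(w)=\prod_{s<s',\ i_s>i_{s'}}\sigma(i_s,i_{s'})\,\sigma(i_{s'},i_s).
\]
Then $\bigoplus_w\kappa(w)T_w$ commutes with $R(\beta)$. As $M_\cO$ is absolutely simple, this operator is a scalar. It is non-zero by (F2).

For general $w$, the subspaces in (F5) and (G4) correspond, with the same grading shift. Their forms are proportional by what we just proved. On both sides, the operator of a thick rung is the sum of the dots in its block.
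\end{proof}

\section{Braidings}\label{sec:braid}

\subsection{The coloured complex}
Let $D$ be an oriented link diagram whose components are coloured by elements of $\{1,\dots,n-1\}$. Rotate each crossing so that both strands point upwards, and draw the rest of $D$ as in Section \ref{sec:webs}. The proof of Lemma \ref{lem:ladder} turns $D$ into a ladder with crossings. We can arrange that each crossing occupies three consecutive uprights $i,i+1,i+2$, labelled $(a,b,0)$ below it and $(0,b,a)$ above it.

The resolutions of this crossing are the subwords
\[
W_s=\big((i+1,s),\,(i,a),\,(i+1,a-s)\big),\qquad 0\le s\le a .
\]
They are the squares that appear in the formula for the braiding in \cite[\S6]{CKM}, up to reflection. They vanish unless $s\le e:=\min(a,b)$. The complex of the crossing is
\begin{align*}
&W_e\to W_{e-1}\to\dots\to W_0&&\text{if it is positive,}\\
&W_0\to\dots\to W_{e-1}\to W_e&&\text{if it is negative,}
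\end{align*}
with $W_e$ in homological degree zero. Each differential is the foam of degree one that splits a thin rung off one of the rungs in column $i+1$, moves it past the rung in column $i$, and merges it into the other. This is the usual complex, written with rungs pointing right \cite{QR,Tub}.

Tensoring over the crossings gives a complex $C(D)=\bigoplus_vH(\Gamma_{w_v})$, where $v$ runs over the choices of one resolution at each crossing. We write $t$ for the homological degree and $\delta$ for the degree inside the state spaces. The quantum degree is $j=\delta-t$, and the differential preserves it. The homology $\KR^{t,j}$ is the coloured $\fsl_n$ homology of the link in the blackboard framing. Adding a positive curl to a component of colour $a$ raises $j$ by $a(n-a)$ and leaves $t$ unchanged \cite{Wu,ETW}.

By Proposition \ref{prop:compare} we may identify $C(D)$ with $\bigoplus_vM(w_v)$. From now on we use the forms $B$ on the summands.

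\subsection{The curvature of a crossing}
Fix a crossing $c$, and fix resolutions of all the others. Write $X_s$ for the variety in which $c$ is resolved as $W_s$. On $X_0$ the representation $\rho$ induces a map $\rho_c:A\to A'$. Here $A$ and $A'$ are the rank $a$ subquotient bundles of the letters $(i+1,a)$ and $(i,a)$. Then $X_s$ parametrizes a point of $X_0$ together with an $s$-dimensional subspace of $\ker\rho_c$. In particular $\dim X_s=\dim X_0-s^2$.

Let $Z_s$ parametrize a point of $X_0$ with nested subspaces of $\ker\rho_c$ of dimensions $s$ and $s+1$. Pulling back to $Z_s$ and pushing forward gives maps
\[
\alpha:M(W_s)\to M(W_{s+1}),\qquad\alpha':M(W_{s+1})\to M(W_s),
\]
which are adjoint for $B$. The map $\alpha$ lowers cohomological degree by $2s$, and $\alpha'$ raises it by $2(s+1)$. Both raise $\delta$ by one.

The variety $Z_s$ is that of the subword $((i+1,s),(i+1,1),(i,a),(i+1,a-s-1))$. So $\alpha$ and $\alpha'$ are the operations ``split, cross, merge'' in $R(\beta)$. They agree with the foam differentials up to signs depending only on $c$ and $s$, which do not change the isomorphism class of the complex. The operators of different crossings commute, since they involve disjoint sets of strands in $R(\beta)$.

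Let $N,S,E,W$ be the faces of $D$ above, below, to the right and to the left of $c$. By \eqref{eq:cell} we have $h_W-h_S=-c_1(A')$ and $h_N-h_E=-c_1(A)$. Put
\[
\Theta_c=c_1(A')-c_1(A)=h_N+h_S-h_E-h_W .
\]

\begin{lem}\label{lem:local}
On $M(W_s)$ we have $\alpha'\alpha-\alpha\alpha'=(-1)^s\Theta_c$.
\end{lem}

\begin{proof}
This is an identity in a quiver Hecke algebra, so by (G2) we may check it in the polynomial representation. Let $y_1,\dots,y_a$ and $z_1,\dots,z_a$ be the Chern roots of $A$ and $A'$, and put $P_k=\prod_l(z_l-y_k)$. A class on $X_s$ is a function $g(I)$ of an $s$-element subset $I\subset\{1,\dots,a\}$. Localization gives
\[
(\alpha g)(I)=\sum_{k\in I}\frac{g(I\smallsetminus k)}{\prod_{l\in I\smallsetminus k}(y_k-y_l)},\qquad
(\alpha'g)(I)=\sum_{k\notin I}\frac{P_k\,g(I\cup k)}{\prod_{l\notin I\cup k}(y_l-y_k)} .
\]
For $k\notin I$ and $k'\in I$, the value $g((I\cup k)\smallsetminus k')$ occurs in both $(\alpha'\alpha g)(I)$ and $(\alpha\alpha'g)(I)$ with the coefficient
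\[
\frac{P_k}{(y_{k'}-y_k)\prod_{l\notin I\cup k}(y_l-y_k)\prod_{l\in I\smallsetminus k'}(y_{k'}-y_l)} .
\]
These terms cancel.

Put $\gamma_k=P_k/\prod_{l\ne k}(y_l-y_k)$. The coefficient of $g(I)$ is $(-1)^s\sum_{k\notin I}\gamma_k$ in the first expression and $(-1)^{s-1}\sum_{k\in I}\gamma_k$ in the second. The difference is $(-1)^s\sum_k\gamma_k$. Finally, expand the partial fraction decomposition
\[
\prod_l\frac{z_l-u}{y_l-u}=1+\sum_k\frac{\gamma_k}{y_k-u}
\]
at $u=\infty$. This gives $\sum_k\gamma_k=\sum_lz_l-\sum_ly_l=\Theta_c$.
\end{proof}

\subsection{Legendrian links}
Let $\epsilon_c$ be the sign of the crossing $c$. Given numbers $\ell_c$, assign $\epsilon_c\ell_c$ to the corners $N,S$ at $c$, and $-\epsilon_c\ell_c$ to the corners $E,W$. Let $a_f$ be the sum of these over the corners of the face $f$. Since $h_f=0$ for the unbounded face, we have
\begin{equation}\label{eq:stokes}
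L:=\sum_{f\text{ bounded}}a_fh_f=\sum_c\epsilon_c\ell_c\,\Theta_c
\end{equation}
as operators on $C(D)$.

\begin{defn}
A {\bf system of heights} for $D$ is a choice of positive rational numbers $\ell_c$ such that $a_f>0$ for every bounded face.
\end{defn}

We give $\bR^3$ the contact form $dz-y\,dx$. The Lagrangian projection is the projection to the $xy$-plane, and its blackboard framing is the contact framing. The next lemma is the familiar area formula of \cite{Chek}.

\begin{lem}\label{lem:heights}
A generic Lagrangian projection of a Legendrian link has a system of heights.
\end{lem}

\begin{proof}
Let $\ell_c$ be the vertical distance between the two strands at $c$. The area of a bounded face is $-\oint y\,dx$, and $y\,dx=dz$ along each edge. So the area is the sum of the jumps of $z$ at the corners, as we go round the boundary with the face on our left.

At the corner $N$ we arrive along the upper left arm and leave along the upper right arm. The upper right arm belongs to the overstrand exactly when $c$ is positive, so the jump is $\epsilon_c\ell_c$. Adjacent corners have opposite jumps. Thus $a_f$ is the area of $f$. The inequalities are strict, so they survive a small perturbation making the $\ell_c$ rational.
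\end{proof}

\begin{lem}\label{lem:lef}
For any system of heights, $L$ satisfies the conclusions of Proposition \ref{prop:hodge} on every summand $M(w_v)$ of $C(D)$. It commutes with the maps $\alpha$ and $\alpha'$ of every crossing.
\end{lem}

\begin{proof}
Let $X'$ be the variety in which every crossing is resolved as $W_0$. The cells of this ladder subdivide the faces of $D$. Distribute the $a_f$ among them as in the proof of Theorem \ref{thm:main}. We get a class on $X'$ that is ample relative to $\Rep$ and acts on each $M(w_v)$ as $L$. It commutes with $\alpha$ and $\alpha'$, since these are defined by correspondences over $X'$.

It remains to show that $X_{w_v}\to X'$ is semismall onto its image. The maps $\rho_c$ are independent blocks of coordinates on the vector bundle $X'$, so it suffices to treat one crossing. The locus where $\rho_c$ has corank $k\ge s$ has codimension $k^2$. The fibre of $X_s$ over it is a Grassmannian of dimension $s(k-s)$. The required inequality is $-k^2+2s(k-s)\le-s^2$, which says that $(k-s)^2\ge0$.
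\end{proof}

\subsection{The vanishing theorem}
Order the crossings. Let $d_c$ be $\alpha'$ if $c$ is positive and $\alpha$ if $c$ is negative, multiplied by the usual Koszul sign coming from the earlier crossings. Given a system of heights, we use the differential
\[
d=\sum_c\sqrt{\ell_c}\;d_c .
\]
Rescaling the summands shows that it still computes $\KR^{t,j}$. We write $\{\ ,\ \}$ for the anticommutator, and we also regard $\delta$ as the degree operator on $C(D)$.

\begin{thm}\label{thm:bochner}
Suppose that $D$ has a system of heights. Then $C(D)$ has a positive definite inner product, for which the bigrading is orthogonal, and a differential $b$ such that
\[
\{d,b\}=-L\qquad\text{and}\qquad\{d,d^*\}=\{b,b^*\}+\delta .
\]
\end{thm}

\begin{proof}
Let $Q$ be the orthogonal sum of the forms $Q(u,v)=(-1)^pB(u,v)$, where $u$ has cohomological degree $2p$. Define $T^\dagger$ by $Q(Tu,v)=Q(u,T^\dagger v)$. Then $L^\dagger=-L$. Between $W_s$ and $W_{s+1}$ we have
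\begin{equation}\label{eq:adjoints}
\alpha^\dagger=(-1)^s\alpha',\qquad(\alpha')^\dagger=(-1)^{s+1}\alpha .
\end{equation}
Put $b=d^\dagger$. Then $b^2=0$, and \eqref{eq:adjoints} gives $b^\dagger=-d$.

{\bf The curvature.} If $c$ is negative, then \eqref{eq:adjoints} and Lemma \ref{lem:local} show that on $W_s$
\[
\{d_c,d_c^\dagger\}=(-1)^s\alpha'\alpha+(-1)^{s-1}\alpha\alpha'=\Theta_c .
\]
If $c$ is positive, they give
\[
\{d_c,d_c^\dagger\}=(-1)^{s+1}\alpha'\alpha+(-1)^s\alpha\alpha'=-\Theta_c .
\]
For $c\ne c'$, the Koszul signs give $\{d_c,d_{c'}^\dagger\}=0$. Summing over the crossings and using \eqref{eq:stokes}, we obtain $\{d,b\}=-L$.

{\bf The inner product.} By Lemma \ref{lem:lef} there is an operator $\Lambda$, preserving each summand, such that $(L,\delta,\Lambda)$ is an $\fsl_2$-triple with $[L,\Lambda]=\delta$. Let $\star=e^Le^{-\Lambda}e^L$. If $u$ is primitive of degree $-k$, then
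\[
\star\,\frac{L^ru}{r!}=(-1)^r\frac{L^{k-r}u}{(k-r)!} .
\]
Define $(u,v)=Q(u,\star v)$. The Lefschetz decomposition is orthogonal for this form. For primitive $u,v$ of degree $-k$ we have
\[
(L^ru,L^rv)=\frac{r!}{(k-r)!}\,Q(u,L^kv).
\]
So the form is symmetric, and it is positive definite by \eqref{eq:HR}. The adjoint of an operator $T$ for it is $T^*=\star^{-1}T^\dagger\star$.

{\bf The K\"ahler identities.} Suppose that $T$ commutes with $L$ and raises $\delta$ by one. Then $T$ is a highest weight vector of weight one for the adjoint action of $\fsl_2$. On such a vector $\star^{-1}$ acts as $\Lambda$ does, so $\star^{-1}T\star=[\Lambda,T]$. Applying this to $b=d^\dagger$ and to $-d=b^\dagger$ gives
\[
d^*=[\Lambda,b],\qquad b^*=-[\Lambda,d].
\]
Now take the commutator of $\Lambda$ with both sides of $\{d,b\}=-L$. The result is $-\{b^*,b\}+\{d,d^*\}=\delta$, as claimed.
\end{proof}

\begin{thm}\label{thm:vanishing}
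Consider an oriented Legendrian link in $\bR^3$, with any fundamental colours and with the contact framing. Its coloured $\fsl_n$ homology satisfies
\[
\KR^{t,j}=0\qquad\text{whenever }t+j>0 .
\]
\end{thm}

\begin{proof}
By Lemma \ref{lem:heights}, Theorem \ref{thm:bochner} applies to a generic Lagrangian projection. A non-zero class of bidegree $(t,j)$ has a representative $u\ne0$ with $du=d^*u=0$. Then
\[
0=\|bu\|^2+\|b^*u\|^2+(t+j)\|u\|^2,
\]
so $t+j\le0$.
\end{proof}

Changing the framing gives the bound stated in the introduction.

\begin{cor}\label{cor:tb}
Let $K$ be a knot with colour $a$ and framing zero. If $\KR^{t,j}(K)\ne0$, then every Legendrian representative of $K$ satisfies
\[
a(n-a)\tb\le-(t+j).
\]
\end{cor}

\begin{example}
The unknot has homology in $t=0$ only, with top quantum degree $a(n-a)$. So we recover the sharp bound $\tb\le-1$ for every $n$ and $a$. For $n=2$, our $j$ is the negative of Khovanov's quantum degree, and Corollary \ref{cor:tb} is the bound of \cite{Ng} in characteristic zero.
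\end{example}

\subsection{Skein lasagna modules}
All colours are now $1$. We recall the definition from \cite{MWW}. A filling of an oriented $4$-manifold $X$ is a framed oriented surface in the complement of finitely many balls, with a prescribed boundary link in $\partial X$. Each ball is labelled by a class in the homology $\KR$ of the link on its boundary. The skein lasagna module is spanned by fillings, modulo isotopy, multilinearity, and the replacement of the contents of any larger ball by their evaluation.

We use two properties of the cobordism maps \cite{ETW,MWW}. A framed cobordism with Euler characteristic $\chi$ and $k$ dots preserves $t$ and raises $j$ by $2k-(n-1)\chi$. An unknotted sphere with $n-1$ dots evaluates to $\pm1$. A dot can be regarded as a small ball labelled by the class $x$ of the unknot.

The next theorem extends the vanishing theorem of Ren and Willis \cite{RenW} to all $n$. The deduction from a Thurston--Bennequin bound follows theirs. Balls are labelled by $\KR$ as normalized above; with the mirror convention, the orientation of $X$ should be reversed.

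\begin{thm}\label{thm:lasagna}
Let $K$ be a Legendrian knot. Suppose that the interior of $X$ contains the $4$-manifold obtained from $B^4$ by attaching a $2$-handle along $K$ with framing at most $\tb(K)$. Then for every $n\ge2$ and every framed link in $\partial X$, the $\fgl_n$ skein lasagna module of $X$ over $\bR$ is zero.
\end{thm}

\begin{proof}
After stabilizing $K$, we may assume that the framing equals $\tb(K)$. Take a filling in general position, with its balls outside the knot trace. Replace the $2$-handle by a thin neighbourhood of its cocore, so that the surface meets it in $r$ parallel copies of the core.

The rest of the knot trace is a ball. Its boundary meets the surface in a framed link $J\cup K_r$, where $K_r$ consists of $r$ parallel copies of $K$ with some orientations. We replace the contents of this ball by their evaluation $v\in\KR^{t,j}(J\cup K_r)$.

Add a small sphere with $n-1$ dots, which changes the filling only by a sign. Isotope this sphere so that it consists of two more parallel cores and a dotted annulus inside the ball. After doing so $k$ times and evaluating again, the filling is represented with a label in
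\[
\KR^{t,\,j+2k(n-1)}(J\cup K_{r+2k}).
\]

We can realize $K_{r+2k}$, with its framing, by vertical translates of $K$ in a thin tube. These are Legendrian. Choose once and for all a Legendrian approximation of $J$ outside the tube. Its contact framing differs from the given framing of $J$ by an amount independent of $k$. By Theorem \ref{thm:vanishing}, the total degrees occurring in $\KR(J\cup K_{r+2k})$ are therefore bounded above independently of $k$. For large $k$ the label is zero, and so is the filling.
\end{proof}

\begin{cor}
For every $n\ge2$, the skein lasagna module over $\bR$ vanishes for $S^2\times S^2$ and for one of the two orientations of $\mathbb{CP}^2$.
\end{cor}

\begin{proof}
A neighbourhood of an embedded sphere of negative self-intersection is the trace of an unknot with framing at most $-1$.
\end{proof}

\end{document}
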